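\documentclass[a4paper,12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\ft}{\mathfrak t}
\newcommand{\reg}{\mathrm{reg}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}

\title{Chow varieties, homology stability and rigid curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
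\maketitle

\begin{abstract}
Let $C_{p,d}(\PP^n)$ be the Chow variety of effective $p$-cycles of degree $d$ in complex projective space. Lawson determined the homotopy type of its limit as $d\to\infty$. We show that for $n\geq4$ and $1\leq p\leq n-2$ the Chow varieties do not satisfy homology stability: their Betti numbers in a fixed range of degrees tend to infinity with $d$. This answers a question of Lawson in the negative. The unstable classes come from smooth curves in $\PP^4$ of arbitrarily large degree which move in families of bounded dimension. These curves are abelian coverings, and we control their deformations by treating the normal bundle as a labelled configuration in a Pontryagin dual torus. By the same method we construct infinitely many rigid curves of positive genus in a single projective space, which settles the rigid curve problem of Harris and Morrison.
\end{abstract}

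\section{Introduction}

Let $0\leq p<n$. The effective $p$-cycles of degree $d$ in complex projective space form a projective algebraic set $C_{p,d}(\PP^n)$, which we equip with its classical topology. Addition of cycles makes the union over all $d$ a graded commutative topological monoid. Adding a fixed linear subspace defines closed embeddings
\begin{equation}\label{eq:sequence}
C_{p,0}(\PP^n)\xrightarrow{s}C_{p,1}(\PP^n)\xrightarrow{s}C_{p,2}(\PP^n)\xrightarrow{s}\cdots
\end{equation}
Lawson \cite{Lawson} proved that the limit has the homotopy type of $\prod_{i=1}^{n-p}K(\Z,2i)$, and that the inclusion of $C_{p,d}(\PP^n)$ into it is surjective on homology in degrees up to $2d$. The question whether this inclusion is $2d$-connected goes back to the same paper. The answer is yes for $p=0$ and $p=n-1$, where the Chow varieties are symmetric powers and projective spaces. In between, the group completion is understood, but even the irreducible components of the individual Chow varieties are not.

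Spaces of representations pose a similar problem. For finitely generated groups $G$ and $A$, with $A$ abelian, Gritschacher \cite{Gri} identifies the graded monoid of unitary representations of $G\times A$ with the tensor product of that of $G$ and the Pontryagin dual $\widehat A$. The underlying idea is that an object with an action of $A$ is a finite configuration in the compact space $\widehat A$, labelled by objects without the action. This holds before group completion and describes every rank in terms of one fixed space. In \cite{Gri} it is used to prove homology stability.

A decomposition of a similar form appears in our disproof of homology stability for (\ref{eq:sequence}). Our labels are vector bundles on a fixed curve $X$, lying in a toric variety $U$ whose torus has fundamental group $A=\Z^r$. Let $Z_m$ be the preimage of $X$ under the $m$-th power map of $U$. The direct image of its normal bundle is a bundle on $X$ with an action of $A$, hence a labelled configuration in $\widehat A$. This gives
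\begin{equation}\label{eq:key}
H^0(Z_m,N_{Z_m/U})\cong\bigoplus_{u\in\widehat A,\ mu=0}H^0(X,N_{X/U}\otimes L_u),
\end{equation}
where the line bundle $L_u$ depends on $u$ but not on $m$ (Proposition \ref{prop:key}). As $m$ grows the configuration fills out $\widehat A$. We choose $X$ so that only finitely many labels have sections. The degree of $Z_m$ then tends to infinity while its space of deformations stays bounded.

Our results are the following.

\subsubsection*{Homology stability}

The sequence (\ref{eq:sequence}) satisfies \emph{homology stability} if, for each $i$, all but finitely many of its maps are isomorphisms on $H_i$.

\begin{theorem}\label{thm:chow}
Let $n\geq4$ and $1\leq p\leq n-2$. There are constants $i_0$ and $\varepsilon>0$ such that, for every field $\F$ and every $d\geq1$,
\[
\sum_{i\leq i_0}\dim\operatorname{coker}\Big(H_i(C_{p,d-1}(\PP^n);\F)\xrightarrow{s_*}H_i(C_{p,d}(\PP^n);\F)\Big)\geq\varepsilon d^{1/3}.
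\]
\end{theorem}

Thus Lawson's question has a negative answer even if $2d$ is replaced by an arbitrary function tending to infinity. Since the Betti numbers are unbounded, no other choice of stabilisation maps can help.

\begin{corollary}
For $n\geq4$, the sequence (\ref{eq:sequence}) satisfies homology stability if and only if $p=0$ or $p=n-1$.
\end{corollary}

The only case that we leave undecided is that of curves in $\PP^3$. There, Chen and Hu \cite{CH2} recently used a component of dimension $4d$ to find odd homology. We too detect classes on individual components; the difficulty is to find components of bounded dimension. Stability statements for Chow varieties are asserted in \cite{CH1}. Insofar as they imply that $s_*$ is rationally surjective in Lawson's range, they are contradicted already by the elementary Example \ref{ex:quadrics}.

\subsubsection*{Curves with few deformations}

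A smooth curve of degree $d$ in $\PP^3$ moves in a family of dimension at least $4d$. In $\PP^4$ there is no lower bound which tends to infinity with the degree.

\begin{theorem}\label{thm:p4}
There are positive integers $\delta,b$ such that, for every $m\geq1$, there is a smooth connected curve $Z\subset\PP^4$ of degree $\delta m^3$ with $h^0(N_{Z/\PP^4})\leq b$.
\end{theorem}

\subsubsection*{Rigid curves}

A smooth connected non-degenerate curve in $\PP^n$ is \emph{rigid} if its orbit under $PGL_{n+1}$ is open in the Hilbert scheme. Rational normal curves are rigid, and Harris and Morrison \cite[\S1.E]{HM} ask whether there are any others. Non-existence has been proved in various ranges of degree and genus by D.~Chen \cite{Chen} and by Keem, Kim and Lopez \cite{KKL}.

\begin{theorem}\label{thm:rigid}
There is an $n$ such that $\PP^n$ contains rigid curves of arbitrarily large genus. They satisfy $h^0(N_{Z/\PP^n})=(n+1)^2-1$.
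\end{theorem}

We have not tried to make $n$, or the constants in the other theorems, explicit.

Abelian coverings are an established source of varieties with controlled deformations. Fantechi and Pardini \cite{FP} and Vakil \cite{Vakil} applied them to Hilbert schemes of curves, and Bauer and Catanese \cite{BC} proved rigidity for an infinite tower of Kummer coverings of a surface. The formula for the line bundles in (\ref{eq:key}) is the standard one, see Pardini \cite{Pardini} and Thomsen \cite{Thomsen}. For Theorem \ref{thm:rigid} we also use the method of producing torsion points from a submersive Betti map, for which see \cite{ACZ}.

\subsubsection*{Organisation of the paper}

Section \ref{sec:toric} introduces the curves $X\subset U$. In Section \ref{sec:cover} we prove (\ref{eq:key}) and draw two consequences. Section \ref{sec:stability} contains the proofs of Theorems \ref{thm:p4} and \ref{thm:chow}. Theorem \ref{thm:rigid} is proved in Section \ref{sec:rigid}, independently of Section \ref{sec:stability}.

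\section{Recollection of toric varieties and their curves}\label{sec:toric}

We work over $\C$ and refer to \cite{CLS} for toric geometry.

\begin{notation}
Let $A=\Z^r$ with $r\geq2$, and let $M$ be the dual lattice. We write $T=A\otimes\C^\times$, $\ft=A\otimes\C$ and $\widehat A=(M\otimes\R)/M$. The character of $T$ given by $w\in M$ is $\chi^w$. The distance from a real number $x$ to $\Z$ is $\|x\|$.
\end{notation}

Let $v_1,\dots,v_k\in A$ be primitive vectors which generate $A$, and any $r$ of which are linearly independent. Let $U$ be the toric variety whose non-zero cones are the $2k$ rays through $\pm v_i$. It is obtained from $T$ by adding disjoint divisors $D_i^\pm$. The variety $U$ is open in a smooth projective toric variety, and every line bundle on $U$ is given by a divisor
\begin{equation}\label{eq:divisor}
E=\sum_i(a_iD_i^++b_iD_i^-).
\end{equation}

\begin{definition}
An \emph{admissible curve of type $(g,k,r)$} is a choice of vectors as above, together with a smooth connected projective curve $X\subset U$ of genus $g$ which meets each $D_i^\pm$ transversally in exactly one point. We write $P_i=X\cap D_i^+$ and $Q_i=X\cap D_i^-$. We let $\Sigma$ be the set of these $2k$ points, and $N_X=N_{X/U}$.
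\end{definition}

\begin{construction}\label{cons:map}
Let $X$ be an abstract smooth projective curve with distinct points $P_i,Q_i$. Suppose that $\sum_i\langle w,v_i\rangle(P_i-Q_i)$ is principal for every $w\in M$. Then there is a map $f\colon X\setminus\Sigma\to T$ for which this is the divisor of $\chi^w\circ f$. Extending $\pm v_i$ to a basis of $A$ gives a chart $\C\times(\C^\times)^{r-1}$ of $U$. In these charts one sees that $f$ extends to $X\to U$, with $f^*D_i^+=P_i$ and $f^*D_i^-=Q_i$. Hence, if $f$ is an injective immersion on $X\setminus\Sigma$, it embeds $X$ as an admissible curve.
\end{construction}

The logarithmic tangent bundle of $U$ is $\ft\otimes\OO_U$. By transversality, an admissible curve therefore has an exact sequence
\begin{equation}\label{eq:normal}
0\to T_X(-\Sigma)\xrightarrow{d\log f}\ft\otimes\OO_X\to N_X\to0.
\end{equation}
At $P_i$ the image of the first map is the line $\C v_i$.

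\section{The coverings and their characters}\label{sec:cover}

Fix an admissible curve $X\subset U$.

\begin{construction}
The $m$-th power map of $T$ extends to a finite flat map $F_m\colon U\to U$, which is the quotient by $A/mA$. Let $Z_m=F_m^{-1}(X)$, and let $\pi\colon Z_m\to X$ be the projection.
\end{construction}

In a chart $\C\times(\C^\times)^{r-1}$, the curve $X$ is a graph over the first coordinate near its boundary point. So $Z_m$ is smooth and transversal to the $D_i^\pm$. The map $\pi$ has ramification index $m$ over $\Sigma$ and is unramified elsewhere. The monodromy around $P_i$ is $v_i$, and as these vectors generate $A$, the curve $Z_m$ is connected. Flatness and the identity $F_m^*E=mE$ give
\begin{equation}\label{eq:degree}
N_{Z_m/U}=\pi^*N_X,\qquad E\cdot Z_m=m^{r-1}\,E\cdot X.
\end{equation}

\begin{proposition}\label{prop:key}
Let $E$ be as in (\ref{eq:divisor}). Then $\pi_*\OO_{Z_m}(E)=\bigoplus_uL_u$, where $u$ runs over the $m$-torsion of $\widehat A$ and, for any lift $w/m$ of $u$,
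\[
L_u\cong\OO_X\left(\sum_i\left\lfloor\frac{a_i+\langle w,v_i\rangle}{m}\right\rfloor P_i+\left\lfloor\frac{b_i-\langle w,v_i\rangle}{m}\right\rfloor Q_i\right).
\]
If $c=\max_i\{|a_i|,|b_i|\}$ and $m>2c$, then
\begin{equation}\label{eq:age}
\deg L_u\leq-\#\{i:\|\langle u,v_i\rangle\|>c/m\}.
\end{equation}
\end{proposition}
\begin{proof}
The rational functions on $Z_m$ on which $A$ acts through the character $u$ are those of the form $\chi^w\pi^*\varphi$ with $\varphi\in\C(X)$. At a point over $P_i$ such a function has order $\langle w,v_i\rangle+m\operatorname{ord}_{P_i}\varphi$. Requiring this to be at least $-a_i$ gives the coefficient of $P_i$, and that of $Q_i$ is found in the same way.

For $m>2c$ the coefficients of $P_i$ and $Q_i$ have sum at most $\lfloor(a_i+b_i)/m\rfloor\leq0$. If $\|\langle u,v_i\rangle\|>c/m$, their sum is $-1$.
\end{proof}

For $E=0$ the projection formula now gives (\ref{eq:key}).

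\begin{corollary}\label{cor:bounded}
Suppose that $H^0(N_X\otimes L)=0$ for every line bundle $L$ of degree at most $-(k-r+1)$. Then, for each $E$, the number $h^0(Z_m,N_{Z_m/U}(E))$ is bounded independently of $m$.
\end{corollary}
\begin{proof}
We may assume $m>2c$. The number in question is $\sum_uh^0(N_X\otimes L_u)$. By (\ref{eq:age}), a term can be non-zero only if $\|\langle u,v_i\rangle\|\leq c/m$ for all $i$ in some set $I$ of $r$ indices. Given $I$, there are $(2c+1)^r$ possibilities for the image of $u$ under $(v_i)_{i\in I}\colon\widehat A\to(\R/\Z)^I$. This homomorphism has finite kernel, so the number of non-zero terms is bounded. Since $\deg L_u\leq0$, the bundle $L_u$ embeds in $\OO_X(gP_1)$ by Riemann--Roch. Hence each term is at most $h^0(N_X(gP_1))$.
\end{proof}

\begin{corollary}\label{cor:lefschetz}
For every vector bundle $\mathcal E$ on $U$, the restriction $H^0(U,\mathcal E)\to H^0(Z_m,\mathcal E)$ is bijective for all sufficiently large $m$.
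\end{corollary}
\begin{proof}
First let $\mathcal E=\OO(E)$. A basis of $H^0(U,\mathcal E)$ is given by the finitely many $\chi^w$ with $-a_i\leq\langle w,v_i\rangle\leq b_i$ for all $i$. For large $m$ they restrict to non-zero sections of distinct summands $L_u$, which proves injectivity.

Suppose that $H^0(L_u)\neq0$. By (\ref{eq:age}), $\|\langle u,v_i\rangle\|\leq c/m$ for all $i$. Each basis vector of $A$ is an integral combination of the $v_i$, so $u$ has a lift $w/m$ with $w$ bounded independently of $m$. For large $m$ every coefficient in Proposition \ref{prop:key} is then $0$ or $-1$, and all must be $0$. Thus $H^0(L_u)$ is spanned by $\chi^w$, which is a section of $\OO(E)$ on $U$.

In general, choose a presentation $\mathcal L_1\to\mathcal L_0\to\mathcal E^\vee\to0$ by sums of line bundles. It restricts to a presentation on $Z_m$. On both $U$ and $Z_m$ we have $H^0(\mathcal E)=\ker(H^0(\mathcal L_0^\vee)\to H^0(\mathcal L_1^\vee))$, and the first case applies.
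\end{proof}

\section{Homology stability}\label{sec:stability}

\subsection{Curves in $\PP^4$}

\begin{lemma}\label{lem:rational}
There is an admissible curve of type $(0,10,4)$ with $N_X\cong\OO(6)^{3}$.
\end{lemma}
\begin{proof}
Take $X=\PP^1$ and distinct points $P_j,Q_j\in\C$. For arbitrary $v_1,\dots,v_{10}\in\C^4$, the form
\[
\omega=\sum_jv_j\Big(\frac1{t-P_j}-\frac1{t-Q_j}\Big)dt
\]
defines a map $T_X(-\Sigma)=\OO(-18)\to\OO^4$. Consider the condition $(*)$ that this is a subbundle with quotient $\OO(6)^3$. It is Zariski open in $(v,P,Q)$ and invariant under $GL_4$.

For $P_j=j$ and $Q_j=-j$ we have $\omega=R(t^2)\,dt/\prod_j(t^2-j^2)$. By partial fractions, $R$ can be any $\C^4$-valued polynomial of degree at most $9$. The choice $R(t^2)=(1,t^6,t^{12},t^{18})$ satisfies $(*)$. Primitive integral vectors are Zariski dense, so $(*)$ also holds for some primitive vectors $v_j$, any four of them independent, with $v_1,\dots,v_4$ the standard basis.

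Fix these vectors and let the points $P_j,Q_j$ be general. The map of Construction \ref{cons:map} is $f=\prod_j\varphi_j^{v_j}$, where $\varphi_j=(t-P_j)/(t-Q_j)$. It is an immersion by $(*)$. For fixed $t\neq t'$ outside $\Sigma$, the ratio $\varphi_j(t)/\varphi_j(t')$ is a non-constant function of $(P_j,Q_j)$ alone. The equation $f(t)=f(t')$ expresses the first four ratios in terms of the others, so it imposes four conditions on $(P,Q)$. As $(t,t')$ has only two parameters, $f$ is injective for general $(P,Q)$. The lemma follows from (\ref{eq:normal}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:p4}]
Take $X\subset U$ from Lemma \ref{lem:rational}. Since $k-r+1=7$, Corollary \ref{cor:bounded} applies. Choose a smooth projective toric fourfold $Y\supset U$ and a very ample divisor $H$ on it.

For given $m$, five general sections of $\OO(H)$ define a morphism $\phi\colon Y\to\PP^4$ which embeds $Z_m$ and is \'etale at some point of $Z_m$. By (\ref{eq:degree}), the image has degree $\delta m^3$ with $\delta=H\cdot X$. Put $E=K_Y+5H$. The adjugate of $d\phi$ is a map $\phi^*T_{\PP^4}\to T_Y(E)$, whose composite with $d\phi$ is multiplication by the Jacobian. It therefore induces a map
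\[
N_{Z_m/\PP^4}\to N_{Z_m/Y}(E).
\]
This map is generically bijective, hence injective. The divisor $E$ does not depend on $m$, so Corollary \ref{cor:bounded} gives the bound.
\end{proof}

\subsection{Components of small dimension}

For the rest of this section assume $p\geq1$ and $q:=n-p\geq2$.

\begin{notation}
For an irreducible $p$-dimensional subvariety $Z\subset\PP^n$, let $N$ be the normal bundle of its smooth locus, and put $\nu(Z)=\dim H^0(Z_\reg,N)$.
\end{notation}

\begin{lemma}\label{lem:dimension}
Every component of the Chow variety through $[Z]$ has dimension at most $\nu(Z)$.
\end{lemma}
\begin{proof}
Assume that $\nu=\nu(Z)$ is finite. For $z\in Z_\reg$, a general linear space $\Lambda$ of dimension $q-1$ through $z$ meets $Z$ only at $z$, and its tangent space maps onto a general hyperplane $\bar\Lambda\subset N_z$. We can thus choose successively $\nu$ pairs $(z_j,\Lambda_j)$ such that no non-zero section $\sigma$ of $N$ has $\sigma(z_j)\in\bar\Lambda_j$ for all $j$.

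The cycles meeting $\Lambda_j$ are cut out by one linear equation on the Chow form. If the lemma failed, there would therefore be a non-constant family of cycles $Z_t$ over a smooth connected curve, with $Z_0=Z$, all of whose members meet every $\Lambda_j$.

Near a point of $Z_\reg$ choose holomorphic coordinates $(x,y)\in\C^p\times\C^q$ with $Z=\{y=0\}$. Since $Z_0$ has multiplicity one, the reduced total space of the family is, near this point, finite of degree one over the $(t,x)$-space. By normality of the latter it is a graph $y=\psi(t,x)$. So the family restricts to a flat deformation of $Z_\reg$. This deformation is non-trivial, since otherwise $Z\subset Z_t$ and hence $Z=Z_t$ for all $t$. Its leading term is a non-zero $\sigma\in H^0(Z_\reg,N)$, given locally by $\psi=t^e\sigma+O(t^{e+1})$.

At $z_j$ we may take $\Lambda_j=\{x=0,\ y_q=0\}$. For small $t$, the non-empty set $Z_t\cap\Lambda_j$ lies near $z_j$, so $\psi_q(t,0)=0$. Hence $\sigma(z_j)\in\bar\Lambda_j$ for all $j$, a contradiction.
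\end{proof}

\begin{lemma}\label{lem:propagate}
Let $Z\subset\PP^n$ be irreducible of degree $d$, and let $\nu=\nu(Z)$.
\begin{enumerate}
\item[(1)] The image $Z'$ of $Z$ under a linear embedding into $\PP^{n+1}$ has $\nu(Z')\leq2\nu$.
\item[(2)] The cone $Z'\subset\PP^{n+1}$ over $Z$ has $\nu(Z')\leq\nu^2$.
\item[(3)] If $Z\subset\PP^4$ is a smooth curve of genus at least two, there is an irreducible surface $Z'\subset\PP^4$ of degree $12d$ with $\nu(Z')\leq26\nu+5$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $N(-1)$ is globally generated, $h^0(Z_\reg,\OO(1))\leq\nu$. In (1) the new normal bundle is $N\oplus\OO(1)$, so the claim follows.

In (2), the total space of $\OO(1)$ over $Z_\reg$ is a dense open subset of $Z'$. The sections of its normal bundle are $\bigoplus_{j\geq0}H^0(Z_\reg,N(-j))$. Each summand has dimension at most $\nu$. If the $j$-th summand is non-zero, multiplication by forms of degree $j$ shows that $j+1\leq\nu$.

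For (3), put $L_1=\OO_Z(1)$, with coordinate sections $s_0,\dots,s_4$. Let $C$ be a curve of genus two and $L_2$ a line bundle of degree six on $C$; it is very ample with $h^0(L_2)=5$. Put $S=Z\times C$ and $L=L_1\boxtimes L_2$. Five general elements of $\langle s_0,\dots,s_4\rangle\otimes H^0(L_2)$ define an immersion $\phi\colon S\to\PP^4$ which is an embedding away from finitely many points. Its image $Z'$ has degree $L^2=12d$. Sections of a bundle on $S$ extend across finite sets, so $\nu(Z')\leq h^0(N_\phi)$.

Let $\mathcal D_L$ be the sheaf of differential operators of order at most one on $L$, an extension of $T_S$ by $\OO_S$. Applying operators to the five sections gives an exact sequence
\[
0\to\mathcal D_L\to L^{\oplus5}\to N_\phi\to0.
\]
So $h^0(N_\phi)\leq25\nu+\dim\mathcal K_S$, where $\mathcal K_S$ is the kernel of $H^1(\mathcal D_L)\to H^1(L)^5$. The same sequence on $Z$ shows that the analogous kernel $\mathcal K_Z$ has dimension at most $\nu$.

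Neither curve has vector fields, so $H^1(T_S)=H^1(T_Z)\oplus H^1(T_C)$. Also $H^1(\OO_S)=H^1(\OO_Z)\oplus H^1(\OO_C)$. It follows that
\[
H^1(Z,\mathcal D_{L_1})\oplus H^1(C,\mathcal D_{L_2})\to H^1(S,\mathcal D_L)
\]
is surjective. The first of our five sections is $\sum_is_i\otimes t_i$ for a basis $(t_i)$ of $H^0(L_2)$. If $(\xi_1,\xi_2)$ annihilates it, the K\"unneth component $\sum_i\xi_1s_i\otimes t_i\in H^1(L_1)\otimes H^0(L_2)$ vanishes, so $\xi_1\in\mathcal K_Z$. As $h^1(\mathcal D_{L_2})=5$, we get $\dim\mathcal K_S\leq\nu+5$.
\end{proof}

We call a component of $C_{p,d}(\PP^n)$ \emph{prime} if it contains a prime cycle, that is, an irreducible variety with multiplicity one. The other cycles form a closed set, so the general member of a prime component is prime.

\begin{corollary}\label{cor:components}
Let $n\geq4$ and $1\leq p\leq n-2$. There are $\delta,b$ such that, for each $m\geq1$, the Chow variety $C_{p,\delta m^3}(\PP^n)$ has a prime component $W_m$ of dimension at most $b$.
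\end{corollary}
\begin{proof}
We may ignore $m=1$ by enlarging $b$. If $q\geq3$, apply parts (1) and (2) of Lemma \ref{lem:propagate} repeatedly to the curves constructed for Theorem \ref{thm:p4}. If $q=2$, then $p\geq2$, and we apply (3) followed by $p-2$ applications of (2). This is possible because $2g(Z_m)-2=18m^4-20m^3>0$. Now use Lemma \ref{lem:dimension}.
\end{proof}

\subsection{Unstable homology classes}

The monoid structure lets us pass from the degrees $\delta m^3$ to all degrees.

\begin{lemma}\label{lem:free}
If $V_1,\dots,V_l$ are prime components, then $V_1+\dots+V_l$ is an irreducible component of a Chow variety. Different multisets of prime components have different sums.
\end{lemma}
\begin{proof}
Let $\Lambda$ be a linear space of codimension $p-1$. It meets every irreducible $p$-dimensional variety in a connected set \cite[Theorem 2.1]{FL}. Proper intersection with $\Lambda$ is continuous, and a limit of cycles with connected support has connected support. So if a member of a prime component meets $\Lambda$ properly, the intersection is connected.

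Choose prime cycles $Z_i\in V_i$ lying on no other component. Projective transformations preserve each component, so we may arrange that $\dim(Z_i\cap Z_j)\leq p-q\leq p-2$ for $i\neq j$. A general $\Lambda$ then cuts the $Z_i$ in disjoint curves. Hence no sum of two or more of the $Z_i$ lies in a prime component. It follows that if $\sum_iZ_i$ lies in a sum of prime components, then these are $V_1,\dots,V_l$ up to order. Every Chow variety is a finite union of such sums, which are closed and irreducible. Both assertions follow.
\end{proof}

\begin{lemma}\label{lem:classes}
For $d\geq1$, the dimension of the cokernel of $s_*$ in $H_{2j}(C_{p,d}(\PP^n);\F)$ is at least the number of $j$-dimensional components of $C_{p,d}(\PP^n)$.
\end{lemma}
\begin{proof}
Write $C=C_{p,d}(\PP^n)$. Components are invariant under $PGL_{n+1}$, so none lies in the closed set of cycles containing the fixed linear subspace. On each $j$-dimensional component $V$ we may thus pick a smooth point $z_V$ of $C$ outside the image of $s$. The map
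\[
H_{2j}(C;\F)\to\bigoplus_VH_{2j}(C,C\setminus\{z_V\};\F)\cong\bigoplus_V\F
\]
annihilates the image of $s_*$ and takes the fundamental classes $[V]$ to a basis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chow}]
Take $\delta,b,W_m$ from Corollary \ref{cor:components}, put $W_0=\{0\}$, and let $\mathrm{Gr}=C_{p,1}(\PP^n)$. Write $d=\delta a+\rho$ with $0\leq\rho<\delta$. Every natural number is a sum of nine non-negative cubes (Wieferich--Kempner). So for each integer $m_0$ with $0\leq m_0\leq a^{1/3}$ we can write $a=m_0^3+m_1^3+\dots+m_9^3$. By Lemma \ref{lem:free}, the sum of $W_{m_0},\dots,W_{m_9}$ and $\rho$ copies of $\mathrm{Gr}$ is a component of $C_{p,d}(\PP^n)$. Its dimension is at most $10b+\delta\dim\mathrm{Gr}$.

By the same lemma, each component arises from at most ten values of $m_0$. There are at least $(d/\delta)^{1/3}$ values in all. Lemma \ref{lem:classes} now proves the theorem with $i_0=20b+2\delta\dim\mathrm{Gr}$ and $\varepsilon=\delta^{-1/3}/10$.
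\end{proof}

\begin{example}\label{ex:quadrics}
The failure of the particular range $2d$ can be seen without coverings. A smooth intersection of ten quadrics in $\PP^{11}$ is a curve of degree $1024$ with $\nu=10\cdot68=680$. Such curves depend on $680$ parameters. By Lemmas \ref{lem:dimension} and \ref{lem:classes}, the map $C_{1,1023}(\PP^{11})\to C_{1,1024}(\PP^{11})$ is not surjective on $H_{1360}$.
\end{example}

\section{Rigid curves}\label{sec:rigid}

By (\ref{eq:key}), the deformations of $X$ in $U$ are inherited by $Z_m$. To make $Z_m$ rigid we therefore need an admissible curve which moves only by translation. We take $(g,k,r)=(5,24,12)$. Then a curve with $2k$ marked points has $3g-3+2k=60$ moduli, and Construction \ref{cons:map} imposes $rg=60$ conditions.

\subsection{The Betti map}

Given a path from $Q$ to $P$ on a curve $X$, let $\alpha_{P,Q}\in H_1(X;\R)$ be the unique class with
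\begin{equation}\label{eq:abel}
\int_{\alpha_{P,Q}}\eta=\int_Q^P\eta\qquad\text{for all }\eta\in H^0(K_X).
\end{equation}

\begin{construction}
Let $X$ have genus five and distinct marked points $P_1,Q_1,\dots,P_{24},Q_{24}$. Let $\mathcal T$ be a small ball in its Kuranishi space, with tangent space $H^1(T_X(-\Sigma))$ at the centre. Identify the homology of all fibres and choose continuously varying paths. For real vectors $v=(v_i)\in(\R^{12})^{24}$, define
\[
\beta_v=\sum_iv_i\otimes\alpha_{P_i,Q_i}\colon\mathcal T\to\R^{12}\otimes H_1(X;\R).
\]
\end{construction}

This is a real analytic map between manifolds of real dimension $120$. For integral $v$, Abel's theorem says that the divisors in Construction \ref{cons:map} are principal exactly where $\beta_v$ takes an integral value.

\begin{lemma}\label{lem:betti}
For some marked curve and some $v$, the derivative of $\beta_v$ at the centre is invertible.
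\end{lemma}
\begin{proof}
Let $X$ be non-hyperelliptic. Using a holomorphic trivialisation of the Hodge bundle, extend each $\eta\in H^0(K_X)$ to forms $\tilde\eta$ on nearby curves. For a tangent vector $\xi$, write the Gauss--Manin derivative as $\nabla_\xi\tilde\eta=\eta'+\xi\cdot\eta$, with $\eta'$ holomorphic and $\xi\cdot\eta$ antiholomorphic. Up to sign, $\xi\cdot\eta$ represents the cup product of $\eta$ with the image of $\xi$ in $H^1(T_X)$. Since $\alpha_{P,Q}$ is real, (\ref{eq:abel}) also holds for antiholomorphic forms. Differentiating it gives
\begin{equation}\label{eq:derivative}
\int_{d\alpha_{P,Q}(\xi)}\eta=\partial_\xi\int_Q^P\tilde\eta-\int_Q^P\eta'-\int_Q^P\xi\cdot\eta.
\end{equation}
This is complex linear in $\xi$. If $\xi$ only moves the points, it equals $\eta(\dot P)-\eta(\dot Q)$. So when $\eta$ vanishes at $P$ and $Q$, it defines a linear form $\ell_{P,Q,\eta}$ on $H^1(T_X)$. The triples $(P,Q,\eta)$ with this property form a vector bundle $I$ of rank three over the space of pairs of distinct points.

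We claim that for $\xi\neq0$ in $H^1(T_X)$, the function $\ell_{P,Q,\eta}(\xi)$ does not vanish on any non-empty open subset of $I$. Suppose it does. Through any point of this subset choose a holomorphic family $(P,Q,\eta_P)$, with $Q$ fixed and $P$ varying in a coordinate disc. The first two terms on the right of (\ref{eq:derivative}) are holomorphic in $P$, hence so is the third. Write $\xi\cdot\eta_P=\sum_ac_a(P)\bar\eta_a$ for a basis $(\eta_a)$ of $H^0(K_X)$; the $c_a$ are holomorphic. Applying $\partial/\partial\bar P$ repeatedly to the third term gives
\[
\sum_ac_a(P)\,\overline{\eta_a^{(j)}(P)}=0\qquad\text{for all }j\geq0.
\]
Thus $\xi\cdot\eta_P$ vanishes to infinite order at $P$, and so is zero. The forms $\eta$ occurring in an open subset of $I$ span $H^0(K_X)$. Hence $\xi$ annihilates the image of $H^0(K_X)^{\otimes2}\to H^0(2K_X)$. This map is surjective by Noether's theorem, so $\xi=0$, proving the claim.

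Four general points $P,Q,P',Q'$ impose independent conditions on $H^0(K_X)$, and so lie on the divisor of a form $\eta$ which is unique up to scale. The resulting triples $(P,Q,\eta)$ are dense in $I$, by a dimension count. By the claim, the linear forms
\[
\lambda\,\ell_{P,Q,\eta}+\lambda'\,\ell_{P',Q',\eta},\qquad\lambda,\lambda'\in\R\setminus\{0\},
\]
have no common non-zero zero. Choose twelve of them which form a basis of $H^1(T_X)^*$. After a small perturbation the $48$ points involved are distinct. Assign to the two pairs in the $j$-th quadruple the vectors $\lambda_je_j$ and $\lambda_j'e_j$, where $e_j$ is the $j$-th basis vector of $\R^{12}$.

Suppose that $d\beta_v(\xi)=0$. Evaluating the $j$-th component on the form vanishing at the $j$-th quadruple shows that $\xi$ maps to zero in $H^1(T_X)$. So $\xi$ only moves the points. Since each quadruple imposes independent conditions on $H^0(K_X)$, it follows that $\xi=0$.
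\end{proof}

\subsection{An admissible curve without moduli}

We also have to ensure that the map $f$ of Construction \ref{cons:map} is an embedding. Let $G_{P,Q}$ be the harmonic function on $X\setminus\{P,Q\}$ with singularities $\log|z|$ at $P$ and $-\log|z|$ at $Q$. It is unique up to a constant. Put
\[
h_v=\sum_iv_iG_{P_i,Q_i}\colon X\setminus\Sigma\to\R^{12}.
\]
Whenever $f$ is defined, $\log|f|-h_v$ is harmonic on $X$ and hence constant.

\begin{definition}
A marked curve together with real vectors $v$ is \emph{separating} if the $v_i$ are pairwise independent, $h_v$ is an injective immersion, and for each $i$ the composite of $h_v$ with $\R^{12}\to\R^{12}/\R v_i$ is an immersion at $P_i$ and $Q_i$. (This composite extends smoothly to these two points.)
\end{definition}

\begin{lemma}\label{lem:separating}
Being separating is an open condition. For fixed $X$ and almost every choice of marked points, it holds for almost every $v$.
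\end{lemma}
\begin{proof}
The last condition makes $h_v$ an injective immersion on fixed punctured discs about the marked points, for all nearby parameters. At the marked points $h_v$ tends to infinity in pairwise distinct directions, uniformly in the parameters. So a point close enough to a marked point cannot have the same image as a point outside the corresponding disc. On the remaining compact part of the curve, being an injective immersion is an open condition.

Fix $x\neq x'$. The equation $G_{P,Q}(x)=G_{P,Q}(x')$ is a non-trivial real analytic condition on $(P,Q)$, as one sees by letting $P$ tend to $x$. The same holds for the vanishing of $dG_{P,Q}$ on a fixed real tangent line at $x$. Pairs $(x,x')$ have four real parameters and tangent lines have three, while we have $24$ independent pairs $(P_i,Q_i)$. So for almost every choice of marked points, the map $(G_{P_i,Q_i})_i$ to $\R^{24}$ is injective, and any $23$ of its components give an immersion wherever they are defined.

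Now $h_v$ is the composite of this map with the linear map $v\colon\R^{24}\to\R^{12}$. Annihilating a given secant or tangent direction imposes $12>4$ conditions on $v$. Hence $h_v$ is an injective immersion for almost every $v$. The remaining requirements are finitely many non-empty Zariski open conditions on $v$.
\end{proof}

\begin{proposition}\label{prop:isolated}
There is an admissible curve of type $(5,24,12)$ such that
\begin{enumerate}
\item[(1)] the $\pm v_i$ are the vertices of a simplicial polytope, and any two of the $v_i$ are part of a basis of $A$;
\item[(2)] $H^0(N_X)=\ft$.
\end{enumerate}
\end{proposition}
\begin{proof}
Start with the marked curve of Lemma \ref{lem:betti}, and perturb the points so that Lemma \ref{lem:separating} applies. The determinant of $d\beta_v$ at the centre is still a non-zero polynomial in $v$. Take $v$ general, close to a collection of pairwise non-parallel unit vectors. Then $d\beta_v$ is invertible, the data are separating, any twelve $v_i$ are independent, and the $\pm v_i$ are the vertices of a simplicial polytope.

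These conditions are open. By the inverse function theorem with parameters, we may shrink $\mathcal T$ and choose a small ball $\Omega$ about $v$ with the following properties. The conditions hold on $\mathcal T\times\Omega$, and $\beta_{v'}(\mathcal T)$ contains a ball of a fixed radius for every $v'\in\Omega$. Since $\beta_{tv'}=t\beta_{v'}$, the map $\beta_{tv'}$ takes an integral value for all $v'\in\Omega$ once $t$ is large enough.

We now use Ekedahl's sieve \cite{Ekedahl}, \cite[Lemmas 20 and 21]{PS}, in this form. Let $\mathcal V\subset\mathbb A^l_\Z$ be closed, with generic fibre of codimension at least two, and suppose that $\mathcal V(\F_\ell)\neq\F_\ell^l$ for every prime $\ell$. Then every non-empty open cone in $\R^l$ contains arbitrarily large integral points whose reduction modulo every prime lies outside $\mathcal V$.

Let $\mathcal V$ be the locus of $24$-tuples of vectors in affine $12$-space which fail to span, or which contain two dependent vectors. It has codimension $11$. Its complement has a point over each $\F_\ell$, since $\F_\ell^{12}$ contains more than $24$ lines. So there are arbitrarily large integral $v$ in the cone over $\Omega$ such that the $v_i$ generate $A$ and any two are part of a basis. Fix such a $v$ and a point of $\mathcal T$ where $\beta_v$ is integral. Construction \ref{cons:map} applies, and $f$ is an injective immersion on $X\setminus\Sigma$ because $\log|f|$ is. This gives an admissible curve satisfying (1).

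A section of $N_X$ is a first-order deformation of $X$ in $U$. Intersecting with the boundary gives a deformation of the marked curve, whose class $\xi\in H^1(T_X(-\Sigma))$ is the image of the section under the connecting map of (\ref{eq:normal}). Along this deformation the divisors $\sum_i\langle w,v_i\rangle(P_i-Q_i)$ remain principal, being the divisors of the $\chi^w$. So $d\beta_v(\xi)=0$, and hence $\xi=0$. Now (2) follows from (\ref{eq:normal}), as $H^0(T_X(-\Sigma))=0$.
\end{proof}

\subsection{Rigidity of the coverings}

Take $X\subset U$ from Proposition \ref{prop:isolated}. Let $Y\supset U$ be the toric variety of the fan over the faces of the polytope with vertices $\pm v_i$. It is simplicial and smooth in codimension two, $-K_Y$ is ample, and $Y\setminus U$ has codimension two. Embed $Y$ in $\PP^n$ by a complete linear system.

The next lemma is an instance of the rigidity of such toric Fano varieties, due to Totaro \cite{Totaro}. We include the short proof.

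\begin{lemma}\label{lem:fano}
We have $h^0(U,N_{U/\PP^n})\leq(n+1)^2-1-12$.
\end{lemma}
\begin{proof}
There is a locally split Euler sequence
\[
0\to\OO_Y^{36}\to\bigoplus_D\OO_Y(D)\to T_Y\to0,
\]
where $D$ runs over the $48$ toric prime divisors \cite[\S8.1]{CLS}. Each $D$ is the round-down of $D+(1-\epsilon)\sum_{D'\neq D}D'$, which is ample for small rational $\epsilon>0$. The round-down of a nef toric $\mathbb Q$-divisor has no higher cohomology \cite[\S9.3]{CLS}. So $H^1(Y,T_Y)=H^1(Y,\OO_Y)=0$.

Since $Y$ is simplicial, the sheaves $\OO_Y(D)$ are Cohen--Macaulay, and hence so is $T_Y$. The singular locus has codimension at least three. Therefore $H^0$ and $H^1$ of $T_Y$, $\OO_Y$ and $\OO_Y(1)$ are unchanged on passing to $Y_\reg$. The Euler sequence of $\PP^n$ gives $h^0(Y_\reg,T_{\PP^n})=(n+1)^2-1$. This space surjects onto the sections of the normal bundle of $Y_\reg$, with kernel containing $\ft$. Finally, sections of this bundle on $U$ extend to $Y_\reg$.
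\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Let $m$ be a prime which divides none of the determinants of twelve of the $v_i$. For a non-zero $m$-torsion point $u\in\widehat A$, at most eleven of the $\langle u,v_i\rangle$ are integers. By (\ref{eq:age}) with $E=0$, we have $\deg L_u\leq-13$. As $X$ has genus five, $L_u$ embeds in $\OO_X(-P_1-P_2)$. By Proposition \ref{prop:isolated} and (\ref{eq:normal}),
\[
H^0(N_X\otimes L_u)\subseteq H^0(N_X(-P_1-P_2))=\C v_1\cap\C v_2=0.
\]
So only $u=0$ contributes to (\ref{eq:key}), and $h^0(N_{Z_m/U})=12$.

For large $m$, apply Corollary \ref{cor:lefschetz} and Lemma \ref{lem:fano} to the last term of
\[
0\to N_{Z_m/U}\to N_{Z_m/\PP^n}\to N_{U/\PP^n}|_{Z_m}\to0.
\]
This gives $h^0(N_{Z_m/\PP^n})\leq(n+1)^2-1$. Corollary \ref{cor:lefschetz} for $\OO(1)$ shows that $Z_m$ is non-degenerate. Its genus is at least five, so its stabiliser in $PGL_{n+1}$ is finite and its orbit has dimension $(n+1)^2-1$. Since $H^0(N_{Z_m/\PP^n})$ is the tangent space of the Hilbert scheme, equality holds and the orbit is open. The genus of $Z_m$ tends to infinity with $m$ by the Riemann--Hurwitz formula.
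\end{proof}

\end{document}
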